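# A short proof of soliton resolution for the Calogero–Moser derivative NLS in $L^2_+$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tian and Zhang recently proved a soliton resolution theorem for the focusing Calogero–Moser derivative NLS in the critical Hardy space, under several structural conditions. For global solutions, they showed that resolution is equivalent to a rigidity condition, which they left unverified. We give a short proof that needs none of the structural conditions and also establishes the rigidity condition. Blow-up and long-time behaviour both follow from one elementary, time-independent compactness statement.

## 1. Introduction

We write $\|\cdot\|$ for the norm of $L^2(\mathbb R)$, $\langle f,g\rangle=\int f\bar g$, $D=-i\partial_x$, $\hat f(\xi)=\int e^{-ix\xi}f\,dx$ and $\mathcal Ff=(2\pi)^{-1/2}\hat f$. Let $\Pi$ be the orthogonal projection onto the Hardy space $L^2_+=\{f:\operatorname{supp}\hat f\subset[0,\infty)\}$, and let $L^2_-$ be its orthogonal complement. In identities between functions, $o(1)$ refers to the $L^2$ norm. We study

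$$i\partial_tu+\partial_x^2u+2u\,D\Pi(|u|^2)=0,\qquad u(t)\in L^2_+ . \tag{1}$$

Its Lax operator is $L_vf=Df-v\Pi(\bar vf)$.

A *smooth solution* is one that is continuous in time with values in $H^\infty_+$. Following [TZ], we call $u\in C([0,T);L^2_+)$ *admissible* ("flow–Lax admissible") if on each $[0,T']$ with $T'<T$ it is a uniform $L^2$ limit of smooth solutions. Such a limit conserves mass. It also solves (1) in distributions, because the nonlinearity is continuous from $L^2_+$ to $H^{-3}$. It is *maximal* if it has no admissible extension to a longer interval.

Let $R(x)=\sqrt2/(x+i)$ and

$$\mathcal M_{\lambda,y,\xi,\theta}f(x)=\lambda^{-1/2}e^{i\theta+i\xi(x-y)}f\Big(\frac{x-y}{\lambda}\Big).$$

We call $\mathcal M_{\lambda,y,\xi,\theta}R$ a *soliton* with carrier $\xi$, and a *bubble* if $\xi=0$. Finally, $\Phi$ denotes the Frank–Read distorted Fourier transform of $L_{u(0)}$, recalled in (F4) below.

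**Theorem 1.** *Let $u$ be a maximal admissible solution on $[0,T)$, with arbitrary datum $q=u(0)\in L^2_+$.*

**(A)** *Suppose $T=\infty$. Let $\mu_1<\dots<\mu_N$ be the eigenvalues of $L_q$, and set*

$$b_j(t)=\mathbf 1_{\{\mu_j\}}(L_{u(t)})u(t),\qquad \xi_j=\max(\mu_j,0),\qquad u_+=\mathcal F^{-1}\Phi q\in L^2_+ .$$

*There are Borel functions $\lambda_j>0$, $y_j$, $\theta_j$ on $[0,\infty)$ such that, with $\mathcal M_j(t)=\mathcal M_{\lambda_j(t),y_j(t),\xi_j,\theta_j(t)}$, as $t\to\infty$,*

$$u(t)=\sum_{j=1}^N\mathcal M_j(t)R+e^{it\partial_x^2}u_++o(1), \tag{2}$$

$$b_j(t)=\mathcal M_j(t)R+o(1),\qquad \lambda_j(t)+|y_j(t)-2\mu_jt|=o(\sqrt t). \tag{3}$$

*Moreover,*

$$\frac{|y_j-y_k|^2}{\lambda_j\lambda_k}\to\infty\quad(j\ne k),\qquad \mathcal M_j(t)^{-1}e^{it\partial_x^2}u_+\rightharpoonup0,\qquad \|q\|^2=2\pi N+\|u_+\|^2. \tag{4}$$

**(B)** *Suppose $T<\infty$. There are a unique $z_T\in L^2_+$, an integer*

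$$N_*=\frac{\|q\|^2-\|z_T\|^2}{2\pi}\ge1,$$

*and bubbles $Q_j(t)=\mathcal M_{\lambda_j(t),y_j(t),0,\theta_j(t)}R$ with Borel parameters on $[0,T)$ such that, as $t\to T$,*

$$u(t)=z_T+\sum_{j=1}^{N_*}Q_j(t)+o(1),\qquad \lambda_j(t)\to0,\qquad \langle Q_j(t),Q_k(t)\rangle\to2\pi\delta_{jk}.$$

*Also $\|\mathbf 1_{[0,\kappa]}(D)Q_j(t)\|\to0$ for every $\kappa<\infty$.*

### Previous results

Gérard and Lenzmann [GL] developed the Lax theory of (1) and classified its solitons. Killip, Laurens and Vişan [KLV] proved global well-posedness in $L^2_+$ below mass $2\pi$. Above that mass, finite-time blow-up can occur [KKK].

Kim and Kwon [KK] proved soliton resolution for $H^1$ blow-up solutions and for global solutions in the weighted space $H^{1,1}$. They do not need the Hardy condition, and they obtain rates. Scattering in $L^2_+$ is due to Chen [C] for the defocusing equation and to Hadama [H] for small mass; see also [KLMV].

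For large focusing data in $L^2_+$, the only result we know is that of Tian and Zhang [TZ, Theorem 1.4]. They assume that $q$ is "analyzable", which consists of four operator-theoretic conditions.

- For $T=\infty$, they prove that resolution, with parameter separation, weak escape of radiation and mass partition, is *equivalent* to their Condition 5.1. That condition says that every sequence $t_n\to\infty$ has a subsequence along which each $b_j(t_n)$ is within $o(1)$ of a soliton with nonnegative carrier. Their profile $\hat u_+=-i\beta_q$ is our $u_+$.
- For $T<\infty$, they prove (B) under an additional "KLV–Ward" condition. Their proof that $N_*\ge1$ also uses a flow constructed under their Condition 8.3.

### What is new

Theorem 1 contains [TZ, Theorem 1.4]. It removes the structural conditions and shows that both sides of the equivalence are true. It also identifies the carriers and gives the localization in (3).

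The proof is much shorter. It uses no Dirichlet compression, scalar model, oscillatory integral estimate, Wold decomposition, sharp inequality, or induction over bubbles. Instead, we let $L_v$ act on all of $L^2(\mathbb R)$, where spatial cutoffs are available. A cutoff at scale $r$ commutes with $L_v$ up to $O(1/r)$, however concentrated $v$ is. Each concentration point can therefore be studied alone. A virial identity shows that it carries mass exactly $2\pi$, and Arzelà–Ascoli shows that this mass is one bubble. We apply this to $u(t)$ when $T<\infty$, and to its pseudo-conformal transform when $T=\infty$.

Several ingredients have antecedents.

- The pseudo-conformal reduction is used in [KK].
- Identity (8) extends the eigenfunction identity of [GL], using the multiplier of [FR, Lemma 3.3].
- Lemmas 6 and 7 are versions of the Galilean identity and the explicit formula of [G, KLV, KLMV]. Explicit formulas are used to identify weak limits in [KLV, C, GGM].
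- The dichotomy between atoms and small mass is the classical one of Sacks–Uhlenbeck and Lions, and (16) is an asymptotic velocity statement in the sense of Enss.
- The channels $b_j$ and the selection device in Lemma 2 appear in [TZ].

No result of [TZ] is used.

## 2. Preliminaries

We quote three basic facts about (1), and the definition of $\Phi$.

**(F1)** [KLV, Lemma 2.1 and Proposition 2.2]. For $p,q\in L^2_+$ and $f\in H^1_+$, we have $\|p\,\Pi(\bar qf)\|\le C\|p\|\|q\|\|f\|_{H^1}$. The operator $L_q$ is self-adjoint on $L^2_+$, with domain $H^1_+$ and essential spectrum $[0,\infty)$.

**(F2)** [GL, Lemma 2.3], [KLV, Proposition 2.3]. Let $u$ be a smooth solution with datum $q$, and let $P_u=i\partial_x^2+2u\,\partial_x\Pi\,\bar u$. The equation $\partial_t\psi=P_{u(t)}\psi$ has a unitary propagator $U(t)$ on $L^2_+$, which propagates $H^\infty_+$ regularity, and

$$u(t)=U(t)q,\qquad L_{u(t)}U(t)=U(t)L_q .$$

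(The statement in [KLV] is for global solutions, but the construction is local in time.)

**(F3)** [GL], [KLV, Lemma 2.4]. Each datum in $H^\infty_+$ generates a unique maximal smooth solution. If its forward lifespan is finite, its forward orbit is not $L^2$-equicontinuous, and hence not precompact in $L^2$.

**(F4)** [FR, Section 4 and Theorem 5.3]. Let $q\in L^2_+$. For all but finitely many $\eta>0$, the Jost function $m_\eta=m_{\mathrm e}(\eta-0i)\in L^\infty$ satisfies

$$(D-\eta)m_\eta=q\Pi(\bar qm_\eta),\qquad m_\eta(x)-e^{i\eta x}\to0\quad(x\to+\infty).$$

The map $\Phi f(\eta)=(2\pi)^{-1/2}\langle f,m_\eta\rangle$ extends from $L^1\cap L^2_+$ to a bounded operator $L^2_+\to L^2(0,\infty)$, and $\Phi=\Phi P_{\rm ac}(L_q)$. We extend $\Phi f$ by zero to $\mathbb R$. In the notation of [TZ], $\beta_q=i\sqrt{2\pi}\,\Phi q$.

**Extension to the whole line.** If $q\in L^2_+$ and $f\in H^1\cap L^2_-$, then $\Pi(\bar qf)=0$. So the formulas for $L_q$ and $P_u$ reduce to $D$ and $i\partial_x^2$ on $L^2_-$. From now on, $L_q$ acts on $L^2(\mathbb R)$ with domain $H^1$. This adds no eigenvalues, the estimate in (F1) holds for all $f\in H^1$, and the Schwartz class $\mathcal S$ is a core. We set $U(t)=e^{it\partial_x^2}$ on $L^2_-$, so that (F2) holds on $L^2(\mathbb R)$.

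**Functional calculus.** Let $A_n,A$ be self-adjoint, with $A_nf\to Af$ on a core for $A$. Then $A_n\to A$ in the strong resolvent sense, so by [RS, Theorem VIII.20],

$$\phi(A_n)\to\phi(A)\ \text{ strongly, for every bounded continuous }\phi. \tag{5}$$

By (F1), this applies to $L_{q_n}$ and $L_q$ whenever $q_n\to q$ in $L^2_+$.

**Solitons.** For $S=\mathcal M_{\lambda,y,\xi,\theta}R$,

$$|S(x)|^2=\frac{2\lambda}{(x-y)^2+\lambda^2},\qquad |\mathcal FS(\zeta)|^2=4\pi\lambda e^{-2\lambda(\zeta-\xi)}\mathbf 1_{\zeta>\xi}. \tag{6}$$

Thus $\|S\|^2=2\pi$. If $S$ has mass less than $\pi/2$ outside an interval, then that interval contains $[y-\lambda,y+\lambda]$.

The following lemma reduces Theorem 1 to statements about subsequences.

**Lemma 2.** *Let $\Delta(t,p)\ge0$ be Borel in $t\in[0,T)$ and continuous in $p$, where $p$ ranges over a separable metric space. Suppose every sequence $t_n\to T$ has a subsequence along which $\Delta(t_n,p_n)\to0$ for suitable $p_n$. Then $\Delta(t,p(t))\to0$ as $t\to T$ for some Borel function $p(t)$.*

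*Proof.* Let $(p^i)$ be a dense sequence. The function $d(t)=\inf_i\Delta(t,p^i)$ is Borel and tends to $0$. Fix a continuous $\omega>0$ that tends to $0$ at $T$. Let $p(t)$ be the first $p^i$ with $\Delta(t,p^i)<d(t)+\omega(t)$. ∎

Throughout, $\chi\in C_c^\infty(-1,1)$ is fixed, with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. We put $\chi_{a,r}(x)=\chi((x-a)/r)$.

## 3. A compactness theorem

This section involves no dynamics, and the potentials need not lie in $L^2_+$.

**Lemma 3.** *Let $v\in L^2$ and $f\in H^1$, with $L_vf\in L^2$. Then*

$$\|L_v(\chi_{a,r}f)-\chi_{a,r}L_vf\|\le\frac Cr\,(1+\|v\|^2)\|f\|. \tag{7}$$

*If $f$ has compact support, then for all real $a,\mu$,*

$$\|f\|^2-\frac1{2\pi}|\langle f,v\rangle|^2=2\operatorname{Im}\langle(L_v-\mu)f,(x-a)f\rangle. \tag{8}$$

*Proof.* The commutator $[\phi,\Pi]$ has kernel $\frac i{2\pi}\frac{\phi(x)-\phi(y)}{x-y}$. It therefore maps $L^1$ to $L^\infty$ with norm at most $\|\phi'\|_\infty/2\pi$. Now (7) follows from

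$$L_v(\phi f)-\phi L_vf=-i\phi'f+v[\phi,\Pi](\bar vf).$$

For (8), we may take $a=\mu=0$, since $\langle L_vf,f\rangle$ and $\langle f,(x-a)f\rangle$ are real. Integration by parts gives $2\operatorname{Im}\langle Df,xf\rangle=\|f\|^2$. With $g=\bar vf$, we also have

$$2i\operatorname{Im}\langle v\Pi g,xf\rangle=\langle[x,\Pi]g,g\rangle=\frac i{2\pi}\Big|\int g\Big|^2 .$$

Subtracting gives (8). ∎

**Lemma 4 (one bubble).** *Let $v_n\in L^2\cap L^\infty$, and let $f_n\in H^1$ be supported in a compact interval $I_n$. Suppose that, for some $a\in\mathbb R$,*

$$\|f_n\|^2\to m>0,\qquad \|v_n-f_n\|_{L^2(I_n)}\to0,\qquad \|(x-a)f_n\|\,\|L_{v_n}f_n\|\to0 .$$

*Then $m=2\pi$, and along a subsequence $f_n=Q_n+o(1)$ for some bubbles $Q_n$.*

*Proof.* Since $\langle f_n,v_n\rangle\to m$, identity (8) gives $m=m^2/2\pi$. Hence $m=2\pi$.

Put $\rho_n=\|(x-a)f_n\|$. Splitting the line at $|x-a|=\rho_n$ gives $\|f_n\|^2\le2\rho_n\|f_n\|_\infty^2+1$. So $\rho_n\|f_n\|_\infty^2\ge1$ for large $n$, and therefore

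$$\|L_{v_n}f_n\|\big/\|f_n\|_\infty^2\to0 .$$

This ratio is invariant under simultaneous translation and $L^2$-scaling of $v_n$ and $f_n$. So is the desired conclusion. We may thus assume

$$|f_n(0)|=\|f_n\|_\infty=1,\qquad \|L_{v_n}f_n\|\to0 .$$

Let $w_n=\mathbf 1_{I_n}v_n$, so that $w_n=f_n+o(1)$. Since $f_n$ is supported in $I_n$,

$$Df_n=w_n\Pi(\bar w_nf_n)+\mathbf 1_{I_n}L_{v_n}f_n=f_n\Pi(|f_n|^2)+o_{L^1}(1)+o_{L^2}(1).$$

The main term is bounded in $L^2$, so $|f_n(x)-f_n(y)|\le C|x-y|^{1/2}+o(1)$ uniformly in $x,y$. By Arzelà–Ascoli, a subsequence converges locally uniformly and weakly in $L^2$ to some $f$, with $|f(0)|=\|f\|_\infty=1$. Also $|f_n|^2\rightharpoonup|f|^2$ in $L^2$. Hence

$$f'=ihf,\qquad h=\Pi(|f|^2).$$

The solutions of this equation are classified in [GL, Lemma 4.1]; here is a direct argument. We have $f,h\in H^1$ and $|f|^2=h+\bar h$. Thus

$$(h+\bar h)'=i(h-\bar h)|f|^2=i(h^2-\bar h^2).$$

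Applying $\Pi$ gives $h'=ih^2$. Since $0\ne h\in L^2_+$, it follows that $h=i/(x-y+i\lambda)$ with $y\in\mathbb R$ and $\lambda>0$. Then $f=c/(x-y+i\lambda)$, and $|f|^2=2\operatorname{Re}h$ gives $|c|^2=2\lambda$.

So $f$ is a bubble. Since $\|f\|^2=2\pi=\lim\|f_n\|^2$, the weak convergence is strong. ∎

**Proposition 5.** *Let $v_n\in L^2\cap L^\infty$ satisfy the following hypothesis.*

**(H)** *For every $\varepsilon>0$ there are $\psi_n\in H^1$ with*

$$\limsup_n\|v_n-\psi_n\|\le\varepsilon,\qquad \sup_n\big(\|\psi_n\|+\|x\psi_n\|+\|L_{v_n}\psi_n\|\big)<\infty .$$

*Then, along a subsequence,*

$$v_n=z+\sum_{j=1}^NQ_{j,n}+o(1). \tag{9}$$

*Here $z\in L^2$, $N\ge0$, and the $Q_{j,n}$ are bubbles whose scales tend to $0$ and whose centres tend to distinct points $a_j$. In particular, $v_n\rightharpoonup z$ and*

$$|v_n|^2dx\to|z|^2dx+2\pi\sum_j\delta_{a_j} \tag{10}$$

*against bounded continuous functions.*

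*Proof.* By (H), the measures $|v_n|^2dx$ are bounded and tight. Pass to a subsequence such that $v_n\rightharpoonup z$ and $|v_n|^2dx\to\nu$ against bounded continuous functions.

Given $a\in\mathbb R$, $r>0$ and $0<\varepsilon\le1$, put $I=[a-r,a+r]$ and $f_n=\chi_{a,r}\psi_n$. By (7),

$$\limsup_n\|L_{v_n}f_n\|\le C_\varepsilon+C/r, \tag{11}$$

where $C_\varepsilon=\sup_n\|L_{v_n}\psi_n\|$ and $C$ is independent of $\varepsilon$ and $r$.

*Step 1: points with $\nu(\{a\})<1$.* Choose $r$, independently of $\varepsilon$, with $\nu(I)<1$. Then $\|v_n\|_{L^2(I)}\le1$ for large $n$. Integrate the modulus of $Df_n=L_{v_n}f_n+v_n\Pi(\bar v_nf_n)$ over $I$ to get

$$\|f_n'\|_{L^1}\le|I|^{1/2}\|L_{v_n}f_n\|+\|v_n\|_{L^2(I)}^2\|f_n\|_\infty\le|I|^{1/2}\|L_{v_n}f_n\|+\tfrac12\|f_n'\|_{L^1}.$$

So $(f_n)$ is bounded in $W^{1,1}(I)$, and hence precompact in $L^2(I)$. Since $\varepsilon$ is arbitrary, $(v_n)$ is precompact in $L^2(a-\frac r2,a+\frac r2)$. It therefore converges strongly to $z$ there.

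*Step 2: points with $m:=\nu(\{a\})\ge1$.* There are finitely many such points, say $a_1,\dots,a_N$. Given $\varepsilon$, choose $r\le\varepsilon$ so small that $rC_\varepsilon\le1$ and $\nu(I\setminus\{a\})\le\varepsilon^2$. Comparing $f_n$ with $\chi_{a,r}v_n$, we find

$$\limsup_n\|v_n-f_n\|_{L^2(I)}\le2\varepsilon,\qquad \limsup_n\|(x-a)f_n\|\le2\varepsilon r .$$

By (11), it follows that

$$\limsup_n\|(x-a)f_n\|\,\|L_{v_n}f_n\|\le2(1+C)\varepsilon .$$

Also, every limit point of $\|v_n\|_{L^2(I)}^2$ lies in $[m,m+\varepsilon^2]$.

Now let $\varepsilon=\varepsilon_n\to0$ sufficiently slowly. This produces intervals $I_n$ shrinking to $a$ and functions $f_n$ satisfying the hypotheses of Lemma 4. Hence $m=2\pi$, and along a subsequence $\mathbf 1_{I_n}v_n=Q_n+o(1)$. By (6), the scale of $Q_n$ tends to $0$ and its centre tends to $a$. Doing this at each $a_j$ gives $I_{j,n}$ and $Q_{j,n}$.

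*Step 3: the remainder.* Let $w_n=v_n-\sum_j\mathbf 1_{I_{j,n}}v_n$. By Step 1, $w_n\to z$ in $L^2$ on every compact set avoiding the $a_j$. Moreover $|w_n|^2dx\to\nu-2\pi\sum_j\delta_{a_j}$, and this finite measure does not charge the $a_j$. So the limiting mass of $w_n$ outside a suitable such compact set is arbitrarily small. Hence $w_n\to z$ in $L^2(\mathbb R)$, which is (9). ∎

## 4. Sequences of smooth solutions

We now verify (H) along the flow and identify the weak limit $z$. Put

$$c_t(x)=e^{ix^2/4t},\qquad c_\infty=1,\qquad \mathcal C_tf(x)=\sqrt{2it}\,e^{-itx^2}f(2tx).$$

The pseudo-conformal map $\mathcal C_t$ is unitary. The formula for the free Schrödinger kernel says that

$$\mathcal C_te^{it\partial_x^2}f=\mathcal F(c_tf). \tag{12}$$

In Lemmas 6 and 7, $u$ is a smooth solution on $[0,t]$ with datum $q$ and propagator $U$, and $t>0$.

**Lemma 6.** *If $f\in L^2$ and $(x+2tD)f\in L^2$, then*

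$$x\,U(t)f=U(t)(x+2tL_q)f. \tag{13}$$

*Let $V=\mathcal C_tU(t)$ and $v=\mathcal C_tu(t)$. For $f\in\mathcal S$ we have $Vf\in H^1$ and*

$$xVf=V\Big(L_q+\frac x{2t}\Big)f,\qquad L_vVf=-V(xf). \tag{14}$$

*Proof.* Write $P_u=-iD^2+2iu\,D_+\bar u$, where $D_+$ has symbol $\xi_+=\max(\xi,0)$. Conjugation by $e^{isx}$ replaces $D$ by $D+s$. For $s>0$,

$$(\xi+s)_+-\xi_+=s\mathbf 1_{\xi>0}+r_s(\xi),\qquad \|r_s\|_{L^1}=s^2/2 .$$

So $r_s(D)$ maps $L^1$ to $L^\infty$ with norm $O(s^2)$. Consequently, in operator norm on $L^2$,

$$[e^{isx},P_u]=2is\,e^{isx}L_u+O(s^2).$$

For $f\in\mathcal S$, differentiate $U(\tau)^*e^{isx}U(\tau)f$ in $\tau$, use (F2), and integrate:

$$U(t)^*\frac{e^{isx}-1}{is}U(t)f=\frac{e^{isx}-1}{is}f+2\int_0^tU(\tau)^*e^{isx}U(\tau)L_qf\,d\tau+O(s).$$

As $s\to0$, the right side tends to $(x+2tL_q)f$. Fatou's lemma gives $xU(t)f\in L^2$, and (13) follows for $f\in\mathcal S$. The general case follows by closure, because $\mathcal S$ is a core for $x+2tD=2t\,\bar c_tDc_t$ and $L_q-D$ is bounded.

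If $f\in\mathcal S$, then $U(t)f\in H^1$ and $xU(t)f\in L^2$, so $Vf\in H^1$. Since $\Pi$ commutes with dilations, direct computation gives

$$x\,\mathcal C_t=\mathcal C_t\,\frac x{2t},\qquad L_v\,\mathcal C_t=\mathcal C_t\,(2tL_{u(t)}-x).$$

Now (14) follows from (13) and (F2). ∎

For $q\in L^2_+$, $t\in(0,\infty]$ and $\operatorname{Im}k\ge0$, define

$$G_{t,k}F(x)=i\,\overline{c_t(x)}\int_{-\infty}^xe^{ik(x-y)}c_t(y)F(y)\,dy,\qquad K_{q,t,k}=\Pi\,\bar q\,G_{t,k}\,q .$$

When $\operatorname{Im}k>0$, we have $G_{t,k}=(D+\frac x{2t}-k)^{-1}$. The kernel of $G_{t,k}$ is always bounded by $1$. Hence $K_{q,t,k}$ has Hilbert–Schmidt norm at most $\|q\|^2$. By dominated convergence, it is jointly continuous in $(q,t,k)$ in that norm, and it tends to $0$ as $\operatorname{Im}k\to\infty$.

Let $\mathcal O$ be the relatively open set of $(q,t,k)$ where $1-K_{q,t,k}$ is invertible. Fix $f$ in the dense subspace $\mathcal S\cap L^2_+$ of $L^2_+$, and define on $\mathcal O$

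$$F_{q,t,k}=f+q\,(1-K_{q,t,k})^{-1}\Pi(\bar q\,G_{t,k}f).$$

This is a continuous map $\mathcal O\to L^1$. Omitting subscripts, it satisfies

$$F=f+q\,\Pi(\bar q\,GF). \tag{15}$$

We identify functions in $L^2_+$ with their holomorphic extensions to the upper half-plane.

**Lemma 7.** *If $(q,t,k)\in\mathcal O$, then $(U(t)f)(2tk)=(e^{it\partial_x^2}F_{q,t,k})(2tk)$.*

*Proof.* Suppose first that $\operatorname{Im}k>0$. Since $q\in H^\infty_+$, we have $F\in L^2_+$. By (15), the function $g=GF$ satisfies

$$\Big(D+\frac x{2t}-k\Big)g=F,\qquad \Big(L_q+\frac x{2t}-k\Big)g=f .$$

Apply (13) to $u$ and to the zero solution, and subtract:

$$U(t)f-e^{it\partial_x^2}F=\Big(\frac x{2t}-k\Big)w,\qquad w=\big(U(t)-e^{it\partial_x^2}\big)g .$$

The two propagators agree on $L^2_-$, so $w\in L^2_+$. Since $xw\in L^2$, we also have $w\in L^1$, and hence $\int w=\hat w(0)=0$. By Cauchy's formula, the value of the left side at $2tk$ is $(4\pi it)^{-1}\int w=0$.

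For real $k$, apply this at $k+i\varepsilon$ and let $\varepsilon\downarrow0$. The limit is justified by three facts: $F$ is continuous in $L^1$; $e^{it\partial_x^2}$ maps $L^1$ boundedly into the bounded continuous functions; and Poisson integrals of such functions converge pointwise. ∎

**Proposition 8.** *Let $u_n$ be smooth solutions on $[0,t_n]$, with $q_n=u_n(0)\to q$ in $L^2$ and $t_n\to t\in(0,\infty]$.*

*(a) If $t<\infty$, then $v_n=u_n(t_n)$ satisfies* (H). *It converges weakly to some $Z_q(t)\in L^2_+$ that depends only on $q$ and $t$.*

*(b) If $t=\infty$, then $v_n=\mathcal C_{t_n}u_n(t_n)$ satisfies* (H). *It converges weakly to $\Phi q$ in $L^2(0,\infty)$.*

*Proof.* Let $U_n$ be the propagator of $u_n$ at time $t_n$, and let $V_n=\mathcal C_{t_n}U_n$.

Take $f\in\mathcal S$ with $\|f-q\|\le\varepsilon$. By (F1), $\|L_{q_n}f\|$ is bounded. In case (a), (F2) and (13) show that $\psi_n=U_nf$ satisfies (H). In case (b), (14) shows that $\psi_n=V_nf$ does.

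By unitarity and density, it remains to identify the weak limits of $U_nf$ and $V_nf$ for $f\in\mathcal S\cap L^2_+$.

(a) For large $\operatorname{Im}k$ we have $(q,t,k)\in\mathcal O$, and Lemma 7 gives

$$(U_nf)(2t_nk)\to\frac1{2\pi}\int_0^\infty e^{2itk\xi-it\xi^2}\hat F_{q,t,k}(\xi)\,d\xi .$$

So every weak limit point of $U_nf$ takes prescribed values on an open subset of the upper half-plane. These values depend only on $q,t,f$, and they determine the limit.

(b) The regularized determinant $\det_2(1-K_{q,\infty,k})$ is bounded and holomorphic in the upper half-plane, and continuous up to $\mathbb R$. It tends to $1$ as $\operatorname{Im}k\to\infty$. Its real zeros therefore form a closed null set. By Lemma 7 and (12), locally uniformly off this set,

$$V_nf(\eta)=\mathcal F(c_{t_n}F_{q_n,t_n,\eta})(\eta)\to\mathcal FF_{q,\infty,\eta}(\eta).$$

We claim that the limit equals $\Phi f(\eta)$ for almost every $\eta>0$. Write $G=G_{\infty,\eta}$ and $F=F_{q,\infty,\eta}$. Integrating the equation in (F4) from $+\infty$ gives $m_\eta=e^{i\eta x}+G^*q\Pi(\bar qm_\eta)$, where $G^*$ has the adjoint kernel. Pair this with $F$ and use (15):

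$$\langle F,m_\eta\rangle=\hat F(\eta)+\langle q\Pi(\bar qGF),m_\eta\rangle=\hat F(\eta)+\langle F-f,m_\eta\rangle .$$

Thus $\hat F(\eta)=\langle f,m_\eta\rangle$, as claimed. Since $V_nf$ is bounded in $L^2$, it converges weakly to $\Phi f$ on $(0,\infty)$. ∎

## 5. Proof of Theorem 1(B)

**Decomposition.** Let $t_n\to T$ with $t_n<T$. Choose smooth solutions $u_n$ with $\sup_{[0,t_n]}\|u_n-u\|\le1/n$. By Propositions 8(a) and 5, along a subsequence,

$$u(t_n)=z_T+\sum_{j=1}^{N_*}Q_{j,n}+o(1),\qquad z_T=Z_q(T).$$

By (10), $2\pi N_*=\|q\|^2-\|z_T\|^2$. So neither $z_T$ nor $N_*$ depends on the sequence. The bubbles concentrate at distinct points, so they are asymptotically orthogonal. Apply Lemma 2 to

$$\Delta=\Big\|u(t)-z_T-\sum_jQ_j\Big\|+\sum_j\lambda_j+\sum_{j\ne k}|\langle Q_j,Q_k\rangle| ,$$

viewed as a function of $t$ and of the parameters of $N_*$ bubbles $Q_j$. This gives the decomposition in (B), with Borel parameters.

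By (6), $\|\mathbf 1_{[0,\kappa]}(D)Q_j(t)\|^2=2\pi(1-e^{-2\kappa\lambda_j(t)})\to0$. In particular $Q_j(t)\rightharpoonup0$. Hence $z_T$ is the weak limit of $u(t)$, and it is unique.

**There is at least one bubble.** Suppose $N_*=0$, so that $\|z_T\|=\|q\|$. Fix $t_n$ and $u_n$ as above, and extend $u_n$ to its maximal lifespan $T_n>t_n$.

If $n_i\to\infty$ and $s_i\to T$ with $s_i<T_{n_i}$, then $u_{n_i}(s_i)\rightharpoonup z_T$ by Proposition 8(a). The norms converge too, so the convergence is strong. Hence there are $\tau\in(0,T)$ and $n_0$ such that

$$\mathcal K=\{u_n(s):\ n\ge n_0,\ |s-T|\le\tau,\ s<T_n\}$$

lies in the closed unit ball about $z_T$. We may assume $t_n>T-\tau$ for $n\ge n_0$.

The set $\mathcal K$ is precompact. Indeed, any sequence in $\mathcal K$ has a subsequence whose times and initial data converge. By Propositions 8(a) and 5, a further subsequence has the form (9). Its squared distance to $z_T$ tends to $\|z-z_T\|^2+2\pi N\le1$, which forces $N=0$.

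By (F3), it follows that $T_n>T+\tau$ for $n\ge n_0$. If $n_i\to\infty$ and $s_i\to s$ in $[T-\tau,T+\tau]$, then $u_{n_i}(s_i)\to Z_q(s)$. This convergence is weak by Proposition 8(a), and strong by precompactness. Therefore $(u_n)$ is uniformly Cauchy on $[T-\tau,T+\tau]$, and so on $[0,T+\tau]$. Its limit is an admissible extension of $u$, contradicting maximality. ∎

## 6. Proof of Theorem 1(A)

Let $\nu_q$ be the spectral measure of $L_q$ in the vector $q$.

**Step 1: eigenvalues.** Suppose $L_qe=\mu e$, and put $e^\rho=\chi_{0,\rho}e$. By (7) and dominated convergence, as $\rho\to\infty$,

$$\|(L_q-\mu)e^\rho\|\le C/\rho,\qquad \|xe^\rho\|=o(\rho). \tag{$*$}$$

Applying (8) to $e^\rho$ recovers the identity $|\langle e,q\rangle|^2=2\pi\|e\|^2$ of [GL]. So the eigenvalues are simple, and they are exactly the atoms of $\nu_q$, each of mass $2\pi$. In particular there are finitely many. Put $e_j=\mathbf 1_{\{\mu_j\}}(L_q)q$.

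**Step 2: choice of approximations.** Fix $t$. Let smooth solutions converge to $u$ on $[0,t]$, with propagators $U^{(i)}$. By (F2) and (5), for bounded continuous $\phi$,

$$U^{(i)}(t)\,\phi(L_q)q\to\phi(L_{u(t)})u(t).$$

Take $\phi=\chi_{\mu_j,r}$ and let $r\to0$. By unitarity, $U^{(i)}(t)e_j\to b_j(t)$. Note also that $b_j$ is Borel, being the pointwise limit of the continuous functions $t\mapsto\chi_{\mu_j,r}(L_{u(t)})u(t)$.

Now let $t_n\to\infty$. We can choose smooth solutions $u_n$, with data $q_n$ and propagators $U_n$ at time $t_n$, such that

$$\sup_{[0,t_n]}\|u_n-u\|+\sum_j\|U_ne_j-b_j(t_n)\|\le1/t_n .$$

Put $V_n=\mathcal C_{t_n}U_n$ and $v_n=V_nq_n$. By Propositions 8(b) and 5, we may pass to a subsequence on which (9) holds, with $z=\Phi q$ on $(0,\infty)$.

**Step 3: the bubbles are the eigenvalue channels.** By (14), $V_n^*xV_nf\to L_qf$ for $f\in\mathcal S$. So (5) gives

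$$V_n^*\,\phi(x)\,V_n\to\phi(L_q)\quad\text{strongly} \tag{16}$$

for bounded continuous $\phi$. Hence $|v_n|^2dx\to\nu_q$. Comparing with (10),

$$\nu_q=|z|^2dx+2\pi\sum_j\delta_{a_j}.$$

By Step 1, the points $a_j$ are exactly the $\mu_j$, and we label them accordingly. By (F1), $\nu_q$ is purely atomic on $(-\infty,0)$, so $z=0$ there. Thus $z=\mathcal Fu_+$. Taking total masses gives $\|q\|^2=2\pi N+\|u_+\|^2$.

For $\phi=\chi_{\mu_j,r}$ with $r$ small, (16) and (9) give

$$V_n\phi(L_q)q=\phi v_n+o(1)=Q_{j,n}+\phi z+o(1).$$

As $r\to0$, we have $\phi(L_q)q\to e_j$ and $\phi z\to0$. Hence $V_ne_j=Q_{j,n}+o(1)$. Also, by (12),

$$\mathcal C_t^{-1}z=e^{it\partial_x^2}(\bar c_tu_+)=e^{it\partial_x^2}u_++o(1).$$

Applying $\mathcal C_{t_n}^{-1}$ therefore yields

$$u(t_n)=\sum_jb_j(t_n)+e^{it_n\partial_x^2}u_++o(1), \tag{17}$$

$$b_j(t_n)=\mathcal C_{t_n}^{-1}Q_{j,n}+o(1)=e^{i(x-2\mu_jt_n)^2/4t_n}S_{j,n}+o(1). \tag{18}$$

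Here $S_{j,n}=\mathcal M_{\lambda_{j,n},y_{j,n},\mu_j,\theta_{j,n}}R$ is a soliton with carrier $\mu_j$. We used $x^2/4t=(x-2\mu t)^2/4t+\mu x-\mu^2t$.

**Step 4: removing the quadratic phase.** Fix $j$ and $B\ge1$. Write $e=e_j$, $\mu=\mu_j$ and $\rho=B\sqrt{t_n}$. By (13), $(*)$, (F1) and $\|q_n-q\|\le1/t_n$,

$$\begin{aligned}\|(x-2\mu t_n)U_ne^\rho\|&\le\|xe^\rho\|+2t_n\|(L_q-\mu)e^\rho\|+2t_n\|(L_{q_n}-L_q)e^\rho\|\\&\le o(\sqrt{t_n})+\frac{2C}B\sqrt{t_n}+O(1).\end{aligned}$$

We have $U_ne^\rho=b_j(t_n)+o(1)$, and $B$ is arbitrary. Chebyshev's inequality and (18) thus give

$$\int_{|x-2\mu t_n|>\delta\sqrt{t_n}}|S_{j,n}|^2\,dx\to0\qquad\text{for every }\delta>0 .$$

On the complementary interval, the quadratic phase factor in (18) differs from $1$ by at most $\delta^2/4$. Using also (6), we conclude that

$$b_j(t_n)=S_{j,n}+o(1),\qquad \lambda_{j,n}+|y_{j,n}-2\mu_jt_n|=o(\sqrt{t_n}). \tag{19}$$

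Suppose $\mu_j<0$. By (6), $S_{j,n}$ has mass $2\pi(1-e^{-2\lambda_{j,n}|\mu_j|})$ at negative frequencies. Since $b_j(t_n)\in L^2_+$, this forces $\lambda_{j,n}\to0$. Replacing the carrier by $0$ then changes $S_{j,n}$ in norm by $\|(e^{i\mu_j\lambda_{j,n}x}-1)R\|\to0$. So in all cases (19) holds with carrier $\xi_j$.

**Step 5: conclusion.** Apply Lemma 2 to

$$\Delta=\|b_j(t)-\mathcal M_{\lambda,y,\xi_j,\theta}R\|+\frac{\lambda+|y-2\mu_jt|}{\sqrt{1+t}} .$$

This gives Borel parameters satisfying (3). Since (17) holds along a subsequence of every sequence $t_n\to\infty$, it holds as $t\to\infty$. Together with (3), this proves (2).

For $j\ne k$, (3) gives $|y_j-y_k|\sim2|\mu_j-\mu_k|\,t$ and $\lambda_j\lambda_k=o(t)$. This proves the separation in (4). For $f,g\in L^1\cap L^2$, the dispersive estimate gives

$$|\langle e^{it\partial_x^2}f,\mathcal M_j(t)g\rangle|\le\Big(\frac{\lambda_j(t)}{4\pi t}\Big)^{1/2}\|f\|_{L^1}\|g\|_{L^1}\to0 .$$

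By density, $\mathcal M_j(t)^{-1}e^{it\partial_x^2}u_+\rightharpoonup0$. The mass identity was proved in Step 3. ∎
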